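\documentclass[12pt]{amsart}
\calclayout
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sv}{sv}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1. #2.}}

\title[Stable knotted vortices]{Stable knotted vortices in the three-dimensional Ginzburg--Landau model}
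\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the magnetic Ginzburg--Landau (abelian Higgs) energy on $\R^3$, with one complex order parameter and no applied field. Our main result is that, for every sufficiently large Ginzburg--Landau parameter, it has nontrivial local minimizers of finite energy. Their vortex lines form a link of large signature, and an energy barrier prevents the type of this link from changing. The model has no topological charge, so the difficulty is to prove that vortex lines do not cross. We deduce this from a multiplicity-one theorem for entire minimizers of the energy without magnetic field, which requires no growth assumption.
\end{abstract}
\maketitle

\section{Introduction}
The Ginzburg--Landau model describes the equilibrium states of a superconductor. Under the name of abelian Higgs model, it is also the simplest gauge theory with spontaneous symmetry breaking. For a homogeneous material filling the whole space, with no applied field, the energy is
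\begin{equation}\label{GL}
GL_\ep(u,A)=\frac12\int_{\R^3}\left(|\nabla_Au|^2+\frac1{2\ep^2}(1-|u|^2)^2+|\curl A|^2\right).
\end{equation}
Here:
\begin{itemize}
\item $u:\R^3\to\C$ is the order parameter. The curves around which its phase winds are the \emph{vortex lines}.
\item $A:\R^3\to\R^3$ is the magnetic potential, $B=\curl A$ is the magnetic field, and $\nabla_A=\nabla-iA$.
\item $1/\ep$ is the Ginzburg--Landau parameter. We take $\ep$ small and write $\tau=|\log\ep|$.
\end{itemize}
The energy does not change under the gauge transformations $(u,A)\to(ue^{i\phi},A+\nabla\phi)$. Writing $\ip zw=\Re(\overline zw)$, its critical points solve
\begin{equation}\label{GLeq}
-(\nabla_A)^2u=\frac1{\ep^2}u(1-|u|^2),\qquad \curl B=\ip{iu}{\nabla_Au}.
\end{equation}

We ask whether \eqref{GL} has stable states of finite energy other than the vacuum. Such a state would be a localized persistent current in the bulk of a superconductor, or a static particle made of closed vortex lines, as in Kelvin's theory of vortex atoms. Derrick's scaling argument only gives
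$$
\int_{\R^3}|B|^2=\int_{\R^3}\left(|\nabla_Au|^2+\frac3{2\ep^2}(1-|u|^2)^2\right).
$$
At the self-dual value $\ep=\sqrt2$, this identity and the bound $|B|\le\frac12(1-|u|^2)$ (see \cite{JT,PS}) force the solution to be trivial. For small $\ep$ it leaves the question open.

\medskip
In two dimensions, stable vortices exist and are protected by their degree \cite{JT,GS}. In bounded three-dimensional samples, local minimizers have been obtained from the topology of the sample \cite{RS}, or by anchoring vortex lines at its boundary \cite{JMS}. None of these mechanisms is available in $\R^3$, where a single vortex ring shrinks and disappears.

\medskip
The search for knotted solitons has therefore turned to richer models; see the survey \cite{RV}. They exist in the Faddeev model, which has a Hopf charge \cite{FN,LY}. They were proposed for two-component superconductors in \cite{BFN}, although the coupling to the supercurrent was found to destabilize them \cite{JS}. Rybakov, Garaud, and Babaev \cite{RGB} found stable knots numerically in two-component models with a strong current--current interaction. They also record the prevailing view that vortex loops and knots in ordinary superconductors are unstable. We prove that stable knots exist in the ordinary model \eqref{GL}. To our knowledge, no such solution was known, rigorously or numerically.

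\subsection{Knotted vortices and the signature}
A ball of radius comparable to $\sqrt N$ can hold $N$ pairwise linked vortex rings at unit distance from one another. Their energy is of order $\tau N^{3/2}$, while the signature of the link they form is of order $N^2$. This exponent $3/4$ is familiar from the study of thick knots and magnetic relaxation \cite{FH,BS,CKS}, and Lin and Yang \cite{LY} used the corresponding sublinear growth to obtain minimizers in the Faddeev model.

We use it to minimize, roughly speaking, the energy minus $\eta$ times the signature. The infimum is negative even for extremely small $\eta$. A local modification changes the signature by a controlled amount, so almost minimizers of this functional are almost minimizers of $GL_\ep$ at small scales. If their vortex lines never touch, then the signature is locally constant near them and exerts no force.

\subsection{Clearing-out and multiplicity one}
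At scale $\ep$ the magnetic field becomes negligible, and we are led to
$$
E_\ep(u;U)=\int_Ue_\ep(u),\qquad e_\ep(u)=\frac12|\nabla u|^2+\frac1{4\ep^2}(1-|u|^2)^2.
$$
By an \emph{entire minimizer} we mean a map $u:\R^3\to\C$ with $|u|\le1$ that minimizes $E_1$ under compactly supported perturbations. The clearing-out theorems of \cite{LR,BBO} exclude vortices where the energy is a small multiple of the logarithm. Sandier and Shafrir \cite{SS} found the sharp threshold: an entire minimizer with $\liminf E_1(u;B_R)/(R\log R)<2\pi$ is constant. The recent preprint \cite{GM} classifies the entire minimizers in $\R^4$ that have the natural energy growth.

Our blow-up limits come with no such growth bound, because the number of vortex lines per unit area is unbounded as $\ep\to0$. We must rule out that many of them focus at one point. We first bound their number by displacing them independently at random, using the $\ep$-level estimates of Rom\'an \cite{Rom}. We then reduce it to one by clearing-out and a Pohozaev-type identity. Minimality is essential here, in view of the helical solutions of \cite{DDMR}.

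\subsection{Main results}
Let $\mathcal M$ consist of the constants $c$ with $|c|=1$ and of the maps $ce^{i\theta_\ell}$, where $\theta_\ell$ is the angle around an oriented line $\ell\subset\R^3$.

\begin{theorem}[Multiplicity one]\label{thm1}
For every $\gamma>0$ there exists $R_\gamma$ such that, for every entire minimizer $u$, every $x\in\R^3$, and every $R\ge R_\gamma$,
$$
E_1(u;B_R(x))\le(2\pi+\gamma)R\log R,\qquad \inf_{V\in\mathcal M}\|u(x+R\,\cdot)-V\|_{L^1(B_1)}\le\gamma .
$$
\end{theorem}

Let $\mathcal C$ be the set of $(u,A)\in H^1_\loc\times L^2_\loc$ with finite energy. We say that a sequence converges in $\mathcal C$ if it converges in $L^2_\loc\times L^2_\loc$ and its energy densities converge in $L^1(\R^3)$ to that of the limit. A configuration is \emph{regular} if a gauge-covariant average of $u$, at a scale comparable to $\ep$, vanishes transversally; see Definition~\ref{def:reg}. The zero set of this average is then a smooth oriented link, which we call the \emph{vortex link}. Our main result is the following.

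\begin{theorem}[Stable knotted vortices]\label{thm2}
For every $p\ge1$ there exists $\ep_0>0$ such that, for every $\ep<\ep_0$, the system \eqref{GLeq} has a smooth solution $(u,A)$ of finite energy in $\R^3$ with the following properties.
\begin{enumerate}[leftmargin=*,label=\normalfont(\alph*)]
\item It is regular, and its vortex link has signature at least $\ep^{-p}$.
\item It is a local minimizer: $GL_\ep(u+\varphi,A+a)\ge GL_\ep(u,A)$ whenever $\varphi$ and $a$ are small in $H^1(\R^3)$.
\item Let $(u_t,A_t)_{0\le t\le1}$ be a continuous path in $\mathcal C$ that starts at $(u,A)$ and satisfies $GL_\ep(u_t,A_t)\le GL_\ep(u,A)+\ep^2$. Then every $(u_t,A_t)$ is regular, its vortex link is isotopic to that of $(u,A)$, and $GL_\ep(u_t,A_t)\ge GL_\ep(u,A)$.
\end{enumerate}
\end{theorem}

\begin{remark}
No symmetry or constraint is imposed on the perturbations. Item {\rm(c)} applies to any evolution that is continuous in $\mathcal C$ and dissipates or conserves energy. Under such an evolution, data close to $(u,A)$ keep their vortex link for all time. We do not prescribe the link, estimate $\ep_0$, or show that the minimum is strict modulo symmetries.
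\end{remark}

\subsection*{Plan of the paper}
Section~\ref{sec:prelim} gathers notation and known results. Section~\ref{sec:comp} contains comparison estimates for entire minimizers. In Section~\ref{sec:link} we attach a link to every configuration and estimate the variation of its signature. Theorems~\ref{thm1} and~\ref{thm2} are proved in Sections~\ref{sec:proof1} and~\ref{sec:proof2}. Section~\ref{sec:proof1} does not use Section~\ref{sec:link}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Mollification and minimal connections}
Fix a smooth radial probability density $\varrho$, positive exactly on $B_1$. Write $\varrho_r=r^{-3}\varrho(\cdot/r)$ and $X_r=X*\varrho_r$. If $G=1/(4\pi|x|)$, then $G-G_r$ vanishes outside $B_r$. Hence $K_rX=\curl((G-G_r)*X)$ has a kernel bounded by $C|x|^{-2}\one_{B_r}$, and
\begin{equation}\label{K}
\curl K_rX=K_r\curl X=X-X_r\qquad\text{if }\diver X=0.
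\end{equation}
We identify $1$-currents with vector measures, denote their mass by $|\cdot|$, and set
$$
\|T\|_{*,U}=\sup\{\ip T\phi:\ \operatorname{supp}\phi\Subset U,\ |\nabla\phi|\le1\},\qquad
M_T(t)=\sup_{|\nabla f|\le1}\int_{\overline B_t}\nabla f\cdot T.
$$
If $T$ is an integral polyhedral cycle, then $M_T(t)$ is the length of a minimal connection between the endpoints of $T\llcorner\overline B_t$ \cite{BCL}. If $\diver T=0$ in $U\supset B_{t_2+a}$ and $t_2\le4$, then \eqref{K} and Stokes' theorem give
\begin{equation}\label{slice}
\int_{t_1}^{t_2}M_T(t)\,dt\le C\left(a|T|(U)+a^{-4}\|T\|_{*,U}\right).
\end{equation}

\subsection{Energy estimates}
Let $j=j(u)=\ip{iu}{\nabla u}$, so that $|\curl j|\le Ce_\ep(u)$. Critical points of $E_\ep$ satisfy $\diver j=0$ and $\diver\mathsf T=0$, where $\mathsf T_{kl}=e_\ep(u)\delta_{kl}-\ip{\partial_ku}{\partial_lu}$. The second identity gives the monotonicity formula
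\begin{equation}\label{mono}
\frac d{dr}\frac{E_\ep(u;B_r)}r\ge\frac1r\int_{\partial B_r}|\partial_ru|^2 .
\end{equation}

\begin{theoremA}[$\ep$-level estimates; {\cite[Theorem 1.1]{Rom}}]\label{thmA}
Let $q>0$ and let $U$ be a ball of radius between $1$ and $5$. If $\ep$ is small and $E_\ep(u;U)\le\tau^3$, then there are an integral polyhedral $1$-current $\nu$ without boundary in $U$ and a set $S\subset\overline U$ such that
$$
|S|+\|\curl j-2\pi\nu\|_{*,U}\le\tau^{-q},\qquad E_\ep(u;S)\ge\pi|\nu|(U)(\tau-C_q\log\tau)-1.
$$
\end{theoremA}
This is the case $A=0$ of the cited theorem. The current built there is $2\pi$ times a sum of minimal connections, and $\nu$ is that sum.

\begin{theoremA}[Clearing-out; {\cite[Theorem 2]{BBO}}]\label{thmB}
There are $C,\alpha>0$ such that every critical point of $E_\ep$ in $B_1$ with $\ep<1/2$ and $E_\ep(u;B_1)\le\gamma\tau$ satisfies $|u(0)|\ge1-C\gamma^\alpha$.
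\end{theoremA}

The next lemma is a version of the projection argument of Hardt, Kinderlehrer, and Lin \cite{HKL}.

\begin{lemma}[Gluing]\label{lem:glue}
Let $u,v$ be $H^1$ maps of modulus at most $1$, let $0\le\chi\le1$ be Lipschitz, and set $U=\{0<\chi<1\}$. There is an $H^1$ map $w$, equal to $u$ where $\chi=0$ and to $v$ where $\chi=1$, such that
$$
E_\ep(w;U)\le C\tau\Big(E_\ep(u;U)+E_\ep(v;U)+\int_U|\nabla\chi|^2|u-v|^2\Big)+C|U|.
$$
\end{lemma}
\begin{proof}
Set $z=(1-\chi)u+\chi v$ and $k=(1-\chi)|u|+\chi|v|\ge|z|$. For $|y|<1/2$ and $|\zeta|\le1$, let $\pi_y(\zeta)$ be the radial projection of $\zeta$ from $y$ to the unit circle, multiplied by $\min\{1,|\zeta-y|/\ep\}$. The map $w=k\pi_y(z/k)$ has the required values where $\chi\in\{0,1\}$, and
$$
|\nabla w|\le\frac{C(|\nabla z|+|\nabla k|)}{\max\{|z/k-y|,\ep\}},\qquad (1-|w|^2)^2\le(1-k^2)^2+\one_{\{|z/k-y|<\ep\}}.
$$
The estimate follows by averaging over $y$.
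\end{proof}

\begin{lemma}[Control by the current]\label{lem:current}
Let $|u|\le1$ and $E_\ep(u;U)\le\tau^3$.
\begin{enumerate}[leftmargin=*,label=\normalfont(\alph*)]
\item If $U\subset B_5$ is a ball or a spherical shell and $V\in W^{1,1}(U,\mathbb S^1)$, then $\|u-cV\|_{L^1(U)}\le C\|j-j(V)\|_{L^1(U)}+C\ep^{1/2}$ for some $|c|=1$.
\item Suppose that $U=B_1$, that $u$ is a critical point with $|u|\ge1-\gamma\ge1/2$, and that $\vartheta$ is harmonic. Then
$$
\int_{B_{1/2}}\Big(|\nabla u-iu\nabla\vartheta|^2+\frac{(1-|u|^2)^2}{\ep^2}\Big)\le C\|j-\nabla\vartheta\|_{L^1(B_1)}^2+C\gamma\|\nabla\vartheta\|_\infty^2+C\ep .
$$
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The gradient of $u\overline V/\max\{|u|,1/2\}$ is bounded by $|j-j(V)|+C(1-|u|^2)|\nabla u|$. Apply Poincar\'e's inequality, whose constant is uniform on these domains.

(b) Write $u=|u|e^{i\varphi}$. Then $\diver(|u|^2\nabla(\varphi-\vartheta))=\diver((1-|u|^2)\nabla\vartheta)$. The Caccioppoli and Sobolev inequalities, with the usual interpolation, give
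$$\|\nabla(\varphi-\vartheta)\|_{L^2(B_{3/4})}\le C\|\nabla(\varphi-\vartheta)\|_{L^1(B_1)}+C\gamma\|\nabla\vartheta\|_\infty.$$
Testing the equation for $|u|$ with $\chi^2(1-|u|)$, for a cutoff $\chi$, bounds the remaining terms by $C\gamma\|\nabla\varphi\|_{L^2(B_{3/4})}^2+C\ep$.
\end{proof}

\subsection{The signature}
We use the following classical properties of the signature $\sigma$ of an oriented link \cite{Mur,GLM}. It is an isotopy invariant, is additive under split unions, changes sign under reflection, and is bounded by the crossing number. It changes by at most $1$ under an oriented band move and by at most $2$ under a crossing change. The torus link $T(N,N)$ has $|\sigma|\ge N^2/4$ for $N\ge2$.

\section{Comparison estimates for entire minimizers}\label{sec:comp}
For an entire minimizer, let $\Phi(x,R)=E_1(u;B_R(x))/R$. Since $|\nabla u|\le C$, we have $\Phi\le CR^2$. For $0\le\mu\le1$, consider the statement
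\begin{equation}\tag{$H_\mu$}
\Phi(x,R)\le C(\log R)^{1+\mu}\quad\text{for all entire minimizers, all $x$, and all $R\ge2$.}
\end{equation}
To work \emph{at scale $R$} means to replace $u$ by $u(x+R\,\cdot)$, which minimizes $E=E_\ep$ with $\ep=1/R$. Here and in Section~\ref{sec:proof1}, $R$ is large, constants do not depend on $u$ or $x$, and $a\lesssim b$ means $a\le C(\log\tau)^Cb$. Multiplying $R$ by a fixed power of $\tau$ changes $\tau$ only by $O(\log\tau)$.

\subsection{First estimates and choice of radii}
\begin{lemma}\label{lem:H1}
The statement $(H_1)$ holds.
\end{lemma}
\begin{proof}
At scale $R$, let $a=(1+E(B_2))^{-1/2}$ and choose a shell in $B_2\setminus B_1$ of thickness $a$ and energy at most $CaE(B_2)$. Gluing $u$ to the constant $1$ across it gives $1+\Phi(x,R)\le C\log R\,(1+\Phi(x,2R))^{1/2}$. Iterate, and use $\Phi\le CR^2$.
\end{proof}

For the rest of this section we assume $(H_\mu)$ and set
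$$
m=\tau^\mu,\qquad\theta=\tau^{-20},\qquad\delta=\theta^{20}.
$$
We fix a large $q$ and call a quantity \emph{negligible} if it is $O(\tau^{C-cq})$, with $c,C>0$ independent of $q$. Let $1\le m'\le m$ be such that
\begin{equation}\label{Jm}
\|\curl j\|_{*,B_r(x)}\le Cm'r^2\qquad\text{for all $x$ and all }\delta\le r\le4\tau^{10}.
\end{equation}
By Theorem~\ref{thmA} we can always take $m'=m$. By \eqref{K}, $j_r-j_{2r}$ is the convolution of $\curl j$ with a smooth kernel of size $r^{-2}$ supported in $\overline B_{2r}$. Using \eqref{Jm}, and Theorem~\ref{thmA} in $B_5$, we get
\begin{equation}\label{LP}
|j_r-j_{2r}|\le\frac{Cm'}r\quad(\delta\le r\le\tau^{10}),\qquad\|j_r-j_{2r}\|_{L^1(B_3)}\le Cmr\quad(\delta\le r\le1).
\end{equation}
Also $\|j-j_\delta\|_{L^1(B_3)}\le C\delta\tau^2$ by \eqref{K}, and $|j_r|\le C\tau/r$ for $r\le2\tau^{10}$ by $(H_1)$. Interpolating and summing over dyadic $r$, we obtain
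\begin{equation}\label{D}
\|j_\delta\|_{L^2(B_3)}^2+\|j\|_{L^1(B_3)}^2\lesssim mm'.
\end{equation}
Write $M(t)=M_{\curl j/2\pi}(t)$, and note that $M(t)\le\int_{\partial B_t}|j|$.

\begin{lemma}[Good radii]\label{lem:good}
For all $t\in[1,2]$ outside a set of measure $1/100$, there are an integral polyhedral cycle $\nu$ in $B_3$ and a set $S\subset\overline B_{t+2\theta}$ such that, with $L=|\nu|(\overline B_t)$ and $M=M_\nu(t)$:
\begin{enumerate}[leftmargin=*,label=\normalfont(\roman*)]
\item $|S|$, $\|\curl j-2\pi\nu\|_{*,B_3}$, and $M-M(t)$ are negligible, and $M(t)\le C\int_1^2M(s)\,ds$;
\item $\pi\tau L\le E(S)+Cm\log\tau$;
\item for $0<a<1$ we have $|\nu|(B_{t+a}\setminus\overline B_t)\le Cma$, and the integrals of $e_\ep(u)$, $|j_\delta|^2$, and $|j-j_\delta|$ over $B_{t+a}\setminus B_{t-a}$ are at most $Ca$ times their integrals over $B_3$.
\end{enumerate}
\end{lemma}
\begin{proof}
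Let $\nu^+$ be given by Theorem~\ref{thmA} in $B_3$. Cover $[1,2]$ by consecutive intervals $I=[t_I,t_I+\theta)$, and let $\nu^I$ and $S$ be given by the same theorem in $B_{t_I+2\theta}$. The cycle $T=\nu^I-\nu^+$ has mass $O(m)$ and negligible $*$-norm in that ball. For all but a negligible fraction of $t\in I$, the quantities $M_T(t)$ and $\|T\llcorner B_t\|_{*,B_3}$ are negligible. For the first use \eqref{slice}, and for the second smooth $\one_{B_t}$ at scale $\tau^{-q/2}$. Let $\nu$ be $\nu^I$ in $B_t$ and $\nu^+$ outside, with the loose ends joined by a minimal connection. The remaining assertions follow from \eqref{slice}, Markov's inequality, and the maximal inequality in the variable $t$.
\end{proof}

We call these radii \emph{good}.

\subsection{Random displacement of vortex lines}
Fix a good radius $t$. Choose standard cutoffs $\chi\in C_c^\infty(B_{3/4})$ and $\chi_1\in C_c^\infty(B_{t+4\theta})$, equal to $1$ on $B_{2/3}$ and $B_{t+3\theta}$, respectively. For $0\le h\le1/100$ and a random vector $y$ with law $\varrho$, set
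$$
\Psi_y(x)=x+(\delta\chi_1(x)+h\chi(x))y .
$$
For a $1$-form or a current $X$, let $\overline X=\EE(\Psi_y)_*X$. This operation commutes with $\curl$. On $U=B_{t+2\theta}$ it smooths at a scale at least $\delta$, so that $\|\overline X\|_{L^\infty(U)}\le C\delta^{-4}\|X\|_{*,B_3}$.

\begin{lemma}[Comparison]\label{lem:comp}
Let $\nu'$ be an integral polyhedral cycle equal to $\nu$ outside $\overline B_t$, with $L'=|\nu'|(\overline B_t)\le L$. Assume either that $\nu'=\nu$ and $\psi=0$, or that $h=0$ and $\psi$ is a vector field supported in $B_{t+\theta}$ with $\curl\psi=2\pi(\nu'-\nu)_\delta$ and $\|\psi\|_{L^2}\le\tau^2$. Then, for $1/\tau\le\xi\le1/2$,
\begin{equation}\label{comp}
E(B_t)-\frac12\|\overline j+\psi\|_{L^2(U)}^2-\pi\tau L'\lesssim h^2m\tau+\xi\tau(L'-M)+\xi^{-2}m .
\end{equation}
\end{lemma}

\begin{proof}
\step1{Decomposition into curves that do not concentrate}
We adapt the surgery of Hernandez and Spector \cite{HS}. Choose a radius in $(t+4\theta,t+5\theta)$ at which $\nu'$ crosses the sphere $O(m)$ times. Inside this sphere, decompose $\nu'$ without cancellation into paths and loops, each parametrized by arclength on an interval. Let $a=\tau^{-q}$. Suppose a curve $\gamma$ has parameters with
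$$s'-s\ge a,\qquad|\gamma(s')-\gamma(s)|\le\xi(s'-s).$$
Take such a pair with $s'-s$ minimal. Replace the arc by its chord, and set aside the loop formed by the arc and the reversed chord. Each operation shortens $\gamma$ by at least half the length of the arc, so the process ends. The remaining paths have total length at least $M-Cm\theta$. Hence the total length, counting the loops set aside, has grown by at most $4\xi(L'-M)+Cm\theta$.

By minimality of the chosen pairs, every resulting curve has length at most $Cr/\xi$ in any ball of radius $r\ge a$. Discard the loops shorter than $a$. Replace the other curves by inscribed polygons with parameter step in $[a,2a]$, or by a single edge if they are shorter than $a$. Finally, move the interior vertices independently at random by at most $a^3$, and fix a typical outcome. We obtain polygons $\gamma_i$, with at most $\tau^{C_q}$ edges in total, such that:
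\begin{itemize}
\item $\|\sum\gamma_i-\nu'\|_{*,B_{t+4\theta}}$ is negligible, and $\sum|\gamma_i|\le L'+4\xi(L'-M)+Cm\theta$;
\item each $\gamma_i$ has length at most $Cr/\xi$ in any ball of any radius $r$;
\item outside a set of total length $\tau^{-10}$, each point of $\gamma_i$ is at distance at least $\tau^{-C_q}$ from the other edges of $\gamma_i$.
\end{itemize}

\step2{The competitor}
Let $\gamma_i'=\Psi_{y_i}(\gamma_i)$, with independent $y_i$. After adding a field of negligible $L^2$ norm to $\overline j+\psi$, we get a field $\beta$ with $\curl\beta=2\pi\sum\EE\gamma_i'$ in $U$.

The cycle $Z_i=\gamma_i'-\EE\gamma_i'$ equals $Z_i^0+Z_i^1$, where $Z_i^0$ is its value for $h=0$ and $Z_i^1$ is a cycle supported in $B_{4/5}$. Outside $B_{4/5}$ we have $\curl G*Z_i^1=\nabla f_i$, with $f_i$ harmonic and vanishing at infinity. Let $\chi_2$ be smooth, equal to $0$ on $B_{9/10}$ and to $1$ outside $B_1$, and set
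$$
\omega_i=\curl G*Z_i-\nabla(\chi_2f_i),\qquad\alpha=\beta+2\pi\sum_i\omega_i .
$$
The $\omega_i$ are independent and centered, and $\|\nabla(\chi_2f_i)\|_{L^2}^2\le C|\gamma_i|^2\le C|\gamma_i|/\xi$. Since $\curl\alpha=2\pi\sum\gamma_i'$ in $U$, we have $\alpha=j(V)$ for some $V\in W^{1,1}(U,\mathbb S^1)$. Let
$$v=\min\{1,\dist(\cdot,\textstyle\bigcup\gamma_i')/\ep\}\,V.$$

\step3{Expected energy}
We have $|\nabla G*\gamma_i'|\le C/(\xi\dist(\cdot,\gamma_i'))$. A point of $U$ lies within $r\ge\ep$ of $\gamma_k'$ with probability at most $\tau^Cr^2$. By independence, the $\ep$-neighborhoods of the curves therefore contribute at most $C\xi^{-2}m$ to $\EE E(v;U)$.

Outside these neighborhoods, $\alpha=\beta+2\pi\sum\omega_i*\varrho_\ep+O(\ep\tau^C)$. The expected squared norm of the main term is at most $\|\beta\|_{L^2(U)}^2+4\pi^2\sum\EE\|\omega_i*\varrho_\ep\|_{L^2(\R^3)}^2$. Curls are orthogonal to gradients, and $G*\varrho_\ep*\varrho_\ep$ is positive definite. Hence
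$$
\EE\|\omega_i*\varrho_\ep\|_{L^2}^2\le\EE\int_{\gamma_i'}\int_{\gamma_i'}\min\Big\{\frac1{4\pi|x-x'|},\frac C\ep\Big\}+\frac{C|\gamma_i|}\xi .
$$
Off the exceptional set of Step 1, the inner integral is at most $\tau/2\pi+C\xi^{-1}\log\tau$. On that set it is at most $C\tau/\xi$. Since $\EE y=0$, we also have $\EE|\gamma_i'|\le(1+C(h+\delta/\theta)^2)|\gamma_i|$. Thus \eqref{comp} holds with $\EE E(v;U)$ in place of $E(B_t)$. In particular $\EE E(v;U)\le\tau^5$.

\step4{Gluing}
On $\Sigma=U\setminus B_{t+\theta}$ we have $\overline j=j_\delta$, $\psi=0$, and $\omega_i=\curl G*Z_i^0$. The last field has $L^1$ norm at most $C|\gamma_i|\delta/\theta$ there. So $\|\alpha-j\|_{L^1(\Sigma)}\le\theta^{18}$ for every outcome. Fix one with $E(v;U)\le\EE E(v;U)$. By Lemma~\ref{lem:current}(a), after multiplying $v$ by a constant phase, $\|u-v\|_{L^2(\Sigma)}^2\le C\theta^{18}$. Some shell of thickness $\theta^2$ in $\Sigma$ carries energy at most $C\theta\tau^5$ for both maps. Gluing across it costs $o(1)$ by Lemma~\ref{lem:glue}, and minimality gives $E(B_t)\le E(v;U)+o(1)$.
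\end{proof}

We apply the lemma first to straight lines, and then to the vortex lines of $u$ itself.

\begin{prop}[Energy and length]\label{prop:length}
For every good radius,
\begin{equation}\label{length}
|E(B_t)-\pi\tau M|+\tau(L-M)\lesssim m^2.
\end{equation}
Moreover, $E(B_1)\lesssim\tau\sqrt{mm'}$.
\end{prop}
\begin{proof}
Let $\nu'$ be a minimal connection in $\overline B_t$ and $\nu$ outside. The connection consists of $O(m)$ segments, so $\|(\nu'\llcorner\overline B_t)_\delta\|_{\dot H^{-1}}^2\lesssim mM$. By (i) and (iii) of Lemma~\ref{lem:good}, $2\pi(\nu\llcorner\overline B_t)_\delta$ differs negligibly from
$$
(\one_{B_t}\curl j)_\delta=\curl(\one_{B_t}j)_\delta+(\mathbf n\times j\,\mathcal H^2\llcorner\partial B_t)_\delta,
$$
where $\mathbf n=x/|x|$. By (iii) and \eqref{D}, the first term has squared $\dot H^{-1}$ norm $\lesssim mm'$. In the second, write $j=j_\delta+(j-j_\delta)$. The part $j_\delta$ obeys the same bound, by the trace inequality. The other part has mass $O(\delta\tau^2)$ and contributes $O(\delta\tau^4)$.

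The field $2\pi\curl G*(\nu'-\nu)_\delta$ is a gradient outside $B_{t+\delta}$. Subtracting the gradient of an $H^1$ extension of its potential, we obtain an admissible $\psi$ with $\|\psi\|_{L^2}^2\lesssim mm'+mM$. Lemma~\ref{lem:comp} with $h=0$ and $\xi=1/2$ gives
$$
E(B_t)-\pi\tau M\lesssim mm'+mM .
$$
By \eqref{D}, $M\lesssim\sqrt{mm'}$. Both claims follow from this, from (ii), and from $M\le L$ and $m\le\tau$.
\end{proof}

\begin{prop}[Non-concentration]\label{prop:noncon}
Let $1/\tau\le h\le1/100$. Let $\phi_k$ be vector fields with $|\nabla\phi_k|\le h^{-2}$, supported in balls of radius $h/4$ in $B_{1/3}$ with bounded overlap. Then
\begin{equation}\label{noncon}
h\sum_k\ip{\curl j}{\phi_k}^2\lesssim h^2m\tau+m^{5/3}.
\end{equation}
\end{prop}
\begin{proof}
Fix a good radius and let $j^\circ=j\one_{U\setminus S}$. By Lemma~\ref{lem:good},
$$
E(B_t)\ge\tfrac12\|j^\circ\|_{L^2}^2+\pi\tau L-Cm\log\tau .
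$$
Since $\|j\|_{L^1(S)}$ is negligible, (iii) gives $\|\overline j\|_{L^2(U)}^2\le\|\overline{j^\circ}\|_{L^2}^2+o(1)$. Since $\EE y=0$,
$$
\|\overline{j^\circ}\|_{L^2}^2\le(1+Ch^2)\|j^\circ\|_{L^2}^2-\mathcal V,\qquad\mathcal V=\EE\|(\Psi_y)_*j^\circ-\overline{j^\circ}\|_{L^2}^2 .
$$
Lemma~\ref{lem:comp} with $\nu'=\nu$ and $\xi=m^{-1/3}/2$, together with \eqref{length}, now gives $\mathcal V\lesssim h^2m\tau+m^{5/3}$. On $B_{2/3}$ the map $\Psi_y$ is a translation, so
$$
\mathcal V\ge ch^{-3}\iint_{x,x'\in B_{1/3},\ |x-x'|<h/2}|j^\circ(x)-j^\circ(x')|^2 .
$$
Up to a negligible error, $\ip{\curl j}{\phi_k}=\int(j^\circ-c_k)\cdot\curl\phi_k$, where $c_k$ is the mean of $j^\circ$ on the $k$th ball. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\section{Tools for vortex links}\label{sec:link}
We return to the magnetic energy. Let $e=\frac12|\nabla_Au|^2+\frac1{4\ep^2}(1-|u|^2)^2$ be the part of its density that involves $u$. Replacing $u$ by $u/\max\{1,|u|\}$ does not increase $e$. All the objects below are defined after this truncation, so we assume $|u|\le1$.

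\subsection{The vortex link}
Let $\sv$ denote the smaller singular value of a real-linear map $\R^3\to\C$. We have $e^{i\theta_\ell}*\varrho=g(\dist(\cdot,\ell))e^{i\theta_\ell}$, with $g$ increasing and $g'(0)>0$. Hence
$$
4\delta_0=\inf_{V\in\mathcal M}\big(|V*\varrho|+\sv(\nabla V*\varrho)\big)(0)\in(0,1].
$$
By Theorem~\ref{thm1} we can fix $R_0$ such that
\begin{equation}\label{R0}
|U*\varrho_{R_0}|+R_0\sv(\nabla U*\varrho_{R_0})\ge3\delta_0\quad\text{in }\R^3
\end{equation}
for every entire minimizer $U$, and also for $U=\min\{1,\dist(\cdot,\ell)\}e^{i\theta_\ell}$.

Set $\lambda=R_0\ep$ and $\widetilde A=A-K_\lambda B$. This potential transforms like $A$ and has smooth curl $B_\lambda$. Smoothness of a function will refer to a gauge in which $\widetilde A$ is smooth, and $D=\nabla-i\widetilde A$. For $z\in\lambda\Z^3$ let
$$\beta_z=\lambda^{1/2}\|B\|_{L^2(B_{10\lambda}(z))},$$
so that $\lambda^{2+k}|\nabla^kB_\lambda|\le C_k\beta_z$ on $B_{9\lambda}(z)$. Let $\widetilde A-\nabla\phi_z$ be the radial gauge centered at $z$. Let $\chi_z=\chi_0((\cdot-z)/\lambda)$ be a partition of unity with $\chi_0\in C_c^\infty(B_1)$. The function
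$$
v=\sum_{\beta_z\le1}\chi_ze^{i\phi_z}\big((e^{-i\phi_z}u)*\varrho_\lambda\big)
$$
is gauge covariant and satisfies $\lambda^k|D^kv|\le C_k$. Poincar\'e's inequality in the radial gauge shows that
\begin{equation}\label{active}
|v(x)|\le\frac12\quad\Longrightarrow\quad\frac1\lambda\int_{B_{20\lambda}(x)}e+\lambda\int_{B_{20\lambda}(x)}|B|^2\ge c .
\end{equation}
In particular $\{|v|\le1/2\}$ is compact.

\begin{definition}\label{def:reg}
A configuration is \emph{regular} if $\beta_z\le1$ for all $z$ and $|v|+\lambda\sv(Dv)\ge\delta_0$ in $\R^3$. Its \emph{vortex link} is $v^{-1}(0)$, with the induced orientation.
\end{definition}

We also need a link for configurations that are not regular. We use a simple form of Donaldson's transversality construction \cite{Don}, at the variable scale
$$
d(x)=\inf_z\Big(\lambda(1+\beta_z)^{-1/2}+\frac1{100}\dist(x,B_{2\lambda}(z))\Big).
$$

\begin{lemma}\label{lem:link}
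One can assign a smooth oriented link $\Gamma(u,A)\subset\{|v|\le1/2\}$ to every configuration in such a way that:
\begin{enumerate}[leftmargin=*,label=\normalfont(\roman*)]
\item if two configurations agree outside a set, then their links agree outside its $C\lambda$-neighborhood;
\item for $x\in\Gamma$, the set $\Gamma\cap B_{cd(x)}(x)$ is a single arc of curvature at most $C/d(x)$;
\item if $(u,A)$ is regular, then $\Gamma$ is isotopic to its vortex link.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the maximal dyadic subcubes $W$ of the grid $\lambda\Z^3$ whose side $d_W$ is at most $\inf_Wd/10$. Neighboring cubes have comparable sizes. Color the cubes by their level and position modulo a fixed large integer, so that cubes of the same color have disjoint doubles. After rescaling $2W$ to unit size, $v$ and $\widetilde A$ are bounded in every $C^k$ in the radial gauge. In that gauge, let $\psi_W$ be a standard cutoff supported in $2W$ and equal to $1$ near $W$.

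We build $w=v+\sum c_W\psi_W$ one color at a time. By Sard's theorem and compactness, for each $a>0$ there is $a'>0$ such that some $|c_W|\le a$ makes the current sum satisfy $|w|+d_W\sv(Dw)\ge a'$ on $W$. For each color, take $a$ much smaller than all the previous $a'$. The final $w$ is then uniformly transverse, and $\Gamma=w^{-1}(0)$ satisfies (ii). If the first $a$ is small, then $|w-v|<1/2$. In the regular case $d\ge\lambda/2$, so also $|w-v|+\lambda|D(w-v)|<\delta_0$. Every convex combination of $v$ and $w$ then vanishes transversally, which gives (iii). For (i), choose each $c_W\psi_W$ as a fixed function of the data on $2W$. No continuity of this choice is needed.
\end{proof}

We set $\sigma(u,A)=\sigma(\Gamma(u,A))$.

\subsection{Variation of the signature}
Tile $\R^3$ by cubes $Q$, called \emph{blocks}, whose side $\rho$ is a multiple of $\lambda$ comparable to $\ep^{-3/2}$. Let $e_Q$ and $b_Q^2$ be the means of $e$ and $|B|^2$ on $Q$. Define
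$$
P_Q=\big(e_Q-\tau^2(1+b_Q)\big)_+,\qquad F(u,A;U)=\int_U\Big(e+\frac12|B|^2+\sum_QP_Q^2\one_Q\Big).
$$
The penalty $P_Q$ discourages blocks that contain many more vortices than their magnetic field requires. It will vanish for the configurations of interest.

\begin{lemma}\label{lem:sign}
If $r\ge100\rho$ and two configurations agree outside $B_{3r/2}(x)$, then
$$
|\sigma(u,A)-\sigma(u',A')|\le C(\tau^4r+\ep^{-7/2})\big(F(u,A;B_{2r}(x))+F(u',A';B_{2r}(x))\big).
$$
\end{lemma}
\begin{proof}
\step1{Reduction to crossings}
Let $\hat d=\min\{d,d'\}$. By Lemma~\ref{lem:link}, we can replace the two links by isotopic inscribed polygons $\Gamma,\Gamma'$, with edges of length comparable to $\hat d$, that agree outside $U=B_{8r/5}(x)$. Let $T,T'$ be their parts in $U$, in general position. Let $Z$ be a very small generic translate of the link $T'-T$. Each component of $T$ bounds a thin ribbon with its translate, and at most two band moves split off this ribbon as an unknot. What remains of $\Gamma\cup Z$ is isotopic to $\Gamma'$.

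Now shrink $Z$ by homotheties toward a generic point $o\in U$. This turns $\Gamma\cup Z$ into a split union, with one crossing change each time $Z$ passes through $\Gamma$. These passages, and the crossings of $Z$ as seen from $o$, correspond to pairs of edges met by one ray from $o$. If $o$ is uniformly distributed, two edges of lengths $l,l'$ at distance $s$ form such a pair with probability at most $Cll'/s^2$. Each edge has $O(1)$ other edges within distance $\hat d$. Therefore
\begin{equation}\label{cross}
|\sigma(\Gamma)-\sigma(\Gamma')|\le C\iint\frac{\mathfrak n(y)\mathfrak n(y')}{|y-y'|^2}\,dy\,dy',
\end{equation}
where $\mathfrak n=\hat d^{-2}$ on the $\lambda$-neighborhood of $T\cup T'$ and $\mathfrak n=0$ elsewhere. The part of the integral near the diagonal accounts for the band moves and the nearby pairs.

\step2{Estimate of the integral}
Let $a(y)$ and $\beta(y)^2$ be the integrals of $e/\lambda$ and $\lambda|B|^2$ over $B_{C\lambda}(y)$, summed over the two configurations. Then $\hat d^{-2}\le\lambda^{-2}(1+\beta)$, and \eqref{active} gives
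$$
\mathfrak n\le C\lambda^{-2}(a+\beta),\qquad\mathfrak n^2\le C\lambda^{-4}(a+\beta^2).
$$
Let $\mathcal F$ be the sum of the two energies in the statement. By the second inequality, the region $|y-y'|\le10\rho$ contributes at most $C\rho\int\mathfrak n^2\le C\rho\lambda^{-2}\mathcal F$ to \eqref{cross}. By the first, the mean of $\mathfrak n$ on a block is at most $C\sum(e_Q+b_Q)$, summed over the neighboring blocks and both configurations. So the remaining region contributes at most $Cr\rho^3\sum(e_Q^2+b_Q^2)$. Finally, multiplying $e_Q\le P_Q+\tau^2(1+b_Q)$ by $e_Q$ gives $e_Q^2\le C\tau^4(P_Q^2+e_Q+b_Q^2)$.
\end{proof}

\subsection{Test configurations}
\begin{lemma}[Filling a cube]\label{lem:fill}
For every potential $A$ and every cube $Q$ of side $r\ge\ep$, there is $u_Q\in H_0^1(Q)$ with $|u_Q|\le1$ and
$$
\int_Qe(u_Q,A)\le C\tau\big(r^3+r^{3/2}\|B\|_{L^2(Q)}\big)+Cr^2/\ep .
$$
\end{lemma}
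\begin{proof}
Let $b^2$ be the mean of $|B|^2$ on $Q$ and let $a=(1+b)^{-1/2}$. Cover $Q$ by subcubes $Q_k$ of side comparable to $a$ with bounded overlap, or by $Q$ alone if $a\ge r$. Take subordinate functions with $\sum\chi_k^2=1$ and $|\nabla\chi_k|\le C/a$, and Coulomb gauges with $\|A-\nabla\phi_k\|_{L^2(Q_k)}\le Ca\|B\|_{L^2(Q_k)}$. Set $\zeta=\sum g_k\chi_ke^{i\phi_k}$, with independent standard complex Gaussians $g_k$. Then $\EE\int_Q|\nabla_A\zeta|^2\le C(1+b)r^3$.

At each point, $\zeta$ is a standard Gaussian, and $\nabla_A\zeta$ is a multiple of $\zeta$ plus an independent term. Hence $w=\zeta/\max\{|\zeta|,\ep\}$ satisfies $\EE|\nabla_Aw|^2\le C\tau\EE|\nabla_A\zeta|^2$ and $\EE(1-|w|^2)^2\le\ep^2$. Choose a good outcome and multiply $w$ by $\min\{1,\dist(\cdot,\partial Q)/\ep\}$.
\end{proof}

To \emph{refill} a union $U$ of nonoverlapping cubes means to replace $u$ by $u_Q$ in each cube, and by $\min\{|u|,\dist(\cdot,U)/\ep\}u/|u|$ outside $U$. Outside $U$, this increases $e$ by at most $C\ep^{-2}$, and only within distance $\ep$ of $U$. For blocks, the result is
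\begin{equation}\label{refill}
e_Q'\le C\tau(1+b_Q)\ \text{ in }U,\qquad e_Q'\le e_Q+C\ep^{1/2}\ \text{ in adjacent blocks.}
\end{equation}

\begin{lemma}[A torus link]\label{lem:torus}
For small $\ep$ and every $N\ge2$, there is a regular configuration with $\sigma\ge N^2/4$ and $F\le C\tau N^{3/2}$.
\end{lemma}
\begin{proof}
Take $N$ points $z_k$ at mutual distance at least $10$ in a disc of radius $r=C\sqrt N$ centered at $0\in\C$. The curves
$$s\mapsto\big((10r+\Re(z_ke^{is}))e^{is},\ \Im(z_ke^{is})\big)\in\C\times\R$$
form a link $T(N,N)$ of length $O(N^{3/2})$, with disjoint tubular neighborhoods of radius $1$. After a reflection if needed, its signature is at least $N^2/4$. Let $V$ be an $\mathbb S^1$-valued map on its complement, equal in each tube to the angular coordinate of the Seifert framing. Let $\omega$ be the angular form of a parallel normal frame, and let $s$ now denote the distance to the link. Set $u=\min\{1,s/\ep\}V$ and $A=j(V)-\chi(s)\omega$, where $\chi=1$ near $0$ and $\chi=0$ on $[1,\infty)$.

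Then $|B|\le C$, and the energy is $O(\tau)$ per unit length and vanishes outside the tubes. Thus all $P_Q$ vanish. At scale $\ep$ and up to gauge, the configuration is uniformly close to a constant or to the model $\min\{1,\dist(\cdot,\ell)\}e^{i\theta_\ell}$, whose mollification vanishes exactly on $\ell$. By \eqref{R0} it is regular, and its vortex link is a small normal graph over the given link.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{sec:proof1}
We start with some elementary geometry. For a good radius $t$, let $f$ be a $1$-Lipschitz function realizing $M$. Decompose $\nu\llcorner\overline B_t$ into loops and paths $\gamma_i$ from $N_i\in\partial B_t$ to $P_i\in\partial B_t$. The numbers $x_i=|\gamma_i|-f(P_i)+f(N_i)$ are nonnegative, and
\begin{equation}\label{excess}
\sum x_i+(\text{length of the loops})=L-M .
\end{equation}
Let $d_i$ be the distance from $0$ to the chord $[N_i,P_i]$. If $x_i\le1$, then $\gamma_i$ stays within $C\sqrt{x_i}$ of this chord. Projecting onto the chord, we see that a path meeting $B_r$ satisfies
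\begin{equation}\label{chord}
|\gamma_i\cap B_r|\le2r+x_i,\qquad|\gamma_i\cap B_r|\le2\sqrt{r^2-(d_i-C\sqrt{x_i})_+^2}+x_i\quad\text{if }x_i\le1.
\end{equation}
We have $|P_i-N_k|+|P_k-N_i|\ge|\gamma_i|+|\gamma_k|-x_i-x_k$ and $|P_i-N_k|^2+|P_i+N_k|^2=4t^2$. Consequently,
\begin{equation}\label{align}
d_i,d_k\le C\varphi,\quad x_i,x_k\le\varphi^2\quad\Longrightarrow\quad|P_i+N_k|\le C\varphi .
\end{equation}
So all such paths follow one oriented diameter within $C\varphi$.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Step 1 improves the growth bound. Steps 2--4 prove the first estimate, and Step 5 proves the second.

\step1{The statement $(H_{1/50})$ holds}
Let $a=10^{-4}$, and assume $(H_\mu)$ with $1/50\le\mu\le1$. We claim that \eqref{Jm} holds with $m'=m\tau^{-a}$. Proposition~\ref{prop:length} then gives $(H_{\mu-a/3})$, and the step follows from Lemma~\ref{lem:H1} by finitely many iterations. Note that $r^{-2}\|\curl j\|_{*,B_r}$ is invariant under rescaling.

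If $\mu\ge9/10$, rescale the given ball to $B_{h/4}$ with $h=m^{1/3}\tau^{-1/2}$. Then \eqref{noncon} gives $h^{-2}\|\curl j\|_{*,B_{h/4}}\lesssim m^{2/3}\tau^{1/4}\le m\tau^{-1/20}$.

If $\mu<9/10$, rescale the ball to $B_\varphi$ with $\varphi=\tau^a\sqrt{m/\tau}$, and suppose that $\|\curl j\|_{*,B_\varphi}\ge m'\varphi^2$. For a good radius we get $|\nu|(B_\varphi)\ge cm'\varphi$, whereas \eqref{length} gives $L-M=o(m'\varphi^2)$. By \eqref{excess} and \eqref{chord}, at least $cm'$ paths meet $B_\varphi$ and have $x_i\le\varphi^2$. By \eqref{align}, they lie within $C\varphi$ of one diameter.

Cover their part in $B_{1/2}$ by $O(1/\varphi)$ balls $B_{C\varphi}(y_k)$, with standard cutoffs $\chi_k$ on the doubled balls, which have bounded overlap. The fields $\phi_k=-\varphi^{-1}(f-f(y_k))\nabla\chi_k$ satisfy $|\nabla\phi_k|\le C\varphi^{-2}$, and
$$
\varphi\sum_k\ip\nu{\phi_k}=\sum_k\int_\nu\chi_k\,df\ge\sum_k\int\chi_k\,d|\nu|-C(L-M)\ge cm'.
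$$
Hence $\varphi\sum\ip{\curl j}{\phi_k}^2\ge cm'^2$. Apply \eqref{noncon} at a scale $\tau^{5a}$ times larger, with $h=C\tau^{-5a}\varphi$. We find
$$
m^2\tau^{-7a}\lesssim m^2\tau^{-8a}+m^{5/3},
$$
which is false for large $\tau$. This proves the claim.

\step2{A long range of conical scales}
From now on $m=\tau^{1/50}$, so the right-hand side of \eqref{length}, with its logarithmic factors, is below $\tau^{1/20}$. Take $x=0$, write $\Phi(s)=\Phi(0,e^s)$, and let $k_0=\lfloor\tau^{1/4}\rfloor$. Fix $0<\gamma<1$. Since $\Phi$ is monotone and $\Phi(3\tau)\le Cm\tau$, averaging gives $s_0\in[\tau,(1+\gamma)\tau]$ such that the increments $\Delta_k=\Phi(s_0+k+1)-\Phi(s_0+k)$ satisfy
$$
\Delta_0+\Delta_1+\Delta_{k_0}\le C_\gamma m,\qquad\sum_{k=0}^{2k_0}\Delta_k\le C_\gamma mk_0 .
$$
Set $\varphi_k^2=(\Delta_k+\tau^{1/20})/\tau$, so that $\varphi_k\le\tau^{-0.36}$.

Work at scale $e^{s_0+k}$, with $0\le k\le2k_0$. Choose a good radius $t\in[1.8,2]$ with its current $\nu$. By \eqref{slice}, we can choose a good radius $t'\in[1,1.2]$ with $M(t')\le|\nu|(B_{t'})$ up to a negligible error. Applying \eqref{length} at both radii, we get
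$$
L/t-|\nu|(B_{t'})/t'\le C\varphi_k^2,\qquad L-M\le\varphi_k^2 .
$$
By \eqref{chord}, a path that meets $B_{t'}$ contributes at least $cd_i^2-Cx_i$ to the first expression. The other paths contribute nonnegative amounts. Let $n_k\le Cm$ be the number of paths meeting $B_{t'}$. These paths satisfy $\sum d_i^2\le C\varphi_k^2$, so by \eqref{align} they follow one oriented line $\ell_k$ through $0$ within $C\varphi_k$. The rest of $\nu$ has length at most $\varphi_k^2$ in $B_1$. In particular $|\nu|(B_{t'})\le2n_kt'+C\varphi_k^2$ and $L\ge2n_kt-C\varphi_k^2$. It follows that
\begin{equation}\label{density}
E(B_r)/r=2\pi n_k(s_0+k)+O(\tau\varphi_k^2)\qquad\text{for }r=t',t,
\end{equation}
and that $\|\curl j-2\pi n_k\ell_k\|_{*,B_1}\le C(1+n_k)\varphi_k=o(1)$.

Comparing consecutive scales shows that $n_k=n$ does not depend on $k$. We will prove that $n\le1$, so assume $n\ge1$. Consecutive lines then make an angle $O(\tau^{-0.36})$. Taking $\ell=\ell_1$ as the $x_3$-axis, we obtain at all these scales
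\begin{equation}\label{line}
\|\curl j-2\pi n\ell\|_{*,B_1}\le Cn\tau^{-0.11}.
\end{equation}

\step3{Clearing-out away from the axis}
At scale $e^{s_0+k}$, let $B_{4r}(y)\subset B_1$ have $r\ge\varphi_k$ and lie at distance at least $C\varphi_k$ from $\ell_k$. There $\nu$ has length at most $\varphi_k^2$. We apply \eqref{slice} and \eqref{length} in this ball and get $E(B_r(y))\le Cr(\tau\varphi_k+\tau^{1/20})$. By Theorem~\ref{thmB}, $|u|\ge1-o(1)$ in $B_{r/2}(y)$. Then Lemma~\ref{lem:current}(b) with $\vartheta=0$ and \eqref{D} give $E(B_{r/4}(y))\lesssim m^2r$. Using this for $k=1$ and summing over dyadic distances to $\ell$, we find, at scale $e^{s_0}$,
\begin{equation}\label{start}
\int_{B_2}e_\ep(u)\dist(\cdot,\ell)^2\lesssim\varphi_1^2m\tau+m^2=o(k_0).
\end{equation}

Now let $k\le k_0+1$ and $X=j-n\nabla\theta_\ell$, which is divergence free. By \eqref{LP}, $\|X-X_r\|_{L^1(B_3)}=o(1)$ for $r=\tau^{-0.03}$. By \eqref{line} at this and larger scales,
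$$|X_r-X_{2r}|\le Cn\tau^{-0.11}(r^{-3}+r^{-1})\quad\text{in }B_3,\qquad\tau^{-0.03}\le r\le\tau^{10}.$$
Hence $\|X\|_{L^1(B_3)}=o(n)$, and Lemma~\ref{lem:current}(b) with $\vartheta=n\theta_\ell$ gives
\begin{equation}\label{equator}
\int_{\{1/2<|x|<2,\ |x_3|<|x|/2\}}\Big(|\nabla u-inu\nabla\theta_\ell|^2+\frac{(1-|u|^2)^2}{\ep^2}\Big)=o(n^2).
\end{equation}

\step4{The Pohozaev-type identity}
Let $\zeta$ be a smooth nondecreasing function of $x_3/|x|$, equal to $\pm1$ where $\pm x_3\ge|x|/2$. In the original variables, set
$$\mathcal T(r)=\int_{\partial B_r}\zeta\,\mathsf T(\mathbf n,\mathbf e_3).$$
Since $\diver\mathsf T=0$, the difference $\mathcal T(r_2)-\mathcal T(r_1)$ is the integral of $\mathsf T(\nabla\zeta,\mathbf e_3)$ over $B_{r_2}\setminus B_{r_1}$. We have $\partial_3\theta_\ell=0$ and $\int_{\partial B_r}\frac12|\nabla\theta_\ell|^2\partial_3\zeta=2\pi/r$. So \eqref{equator} gives
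\begin{equation}\label{force}
\mathcal T(r_2)-\mathcal T(r_1)=(2\pi+o(1))n^2k_0\qquad\text{for }r_1\in e^{s_0}[1,2],\ r_2\in e^{s_0+k_0}[1,2].
\end{equation}

On the other hand, the eigenvalues of $\mathsf T$ lie in $[-e_1(u),e_1(u)]$. Moreover $\mathsf T(\mathbf n,\mathbf n)=e_1(u)-|\partial_ru|^2$, and $Y=\mathbf n-\zeta\mathbf e_3$ satisfies $|Y|^2+|Y\cdot\mathbf n|\le C\dist(x,\ell)^2/r^2$. Therefore
$$
0\le\int_{\partial B_r}e_1(u)-\mathcal T(r)\le C\int_{\partial B_r}\Big(|\partial_ru|^2+e_1(u)\frac{\dist(x,\ell)^2}{r^2}\Big).
$$
Average over $r\in e^{s_0+k}(t',t)$, for $k=0$ and $k=k_0$. By \eqref{density}, the mean of $\int_{\partial B_r}e_1(u)$ is $2\pi n(s_0+k)+o(k_0)$. For $k=0$, the mean of the right-hand side is $o(k_0)$, by \eqref{mono} and \eqref{start}. Thus \eqref{force} yields $(1+o(1))n^2\le n$, and $n=1$.

In all cases $n\le1$. By \eqref{density} and monotonicity, $\Phi(\tau)\le\Phi(s_0)\le2\pi(1+\gamma)\tau+o(\tau)$. This proves the first estimate of the theorem, and in particular $(H_0)$.

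\step5{Blow-down}
Consider any sequence of entire minimizers, centers, and scales tending to infinity. Now $m=1$. By Theorem~\ref{thmA}, a subsequence of $\curl j$ converges locally in $*$-norm to a current $2\pi\nu_\infty$. At any fixed multiple of the scale, a good radius has $L\le2t+o(1)$ and $L-M=o(1)$. A chord of $B_t$ passing within $1/2+o(1)$ of the origin is longer than $3t/2$. So at most one path meets $B_{1/2}$, and it converges to a segment. Hence $\nu_\infty$ is zero or a single line of multiplicity one, that is, $2\pi\nu_\infty=\curl j(V)$ with $V\in\mathcal M$. Each $j_r-j_{2r}$ converges to the corresponding expression for $V$, and the bounds \eqref{LP} are summable. Thus $j\to j(V)$ in $L^1(B_1)$. Lemma~\ref{lem:current}(a) completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{sec:proof2}
Set
$$
N=\lceil\ep^{-2p-40}\rceil,\qquad n=N^2/4,\qquad\eta=\tau^2N^{-1/2}\le\ep^{p+19},
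$$
and consider, on configurations with $|u|\le1$, the functional
$$
\mathcal G(u,A)=F(u,A;\R^3)-\eta\min\{\sigma(u,A),n\}.
$$
By Lemma~\ref{lem:torus}, $-\eta n\le\inf\mathcal G\le-\frac23\eta n$. We call $(u,A)$ an \emph{almost minimizer} if $\mathcal G(u,A)\le\inf\mathcal G+2\ep^2$. In that case
\begin{equation}\label{global}
F(u,A;\R^3)\le\eta n/2,\qquad\sigma(u,A)\ge n/2 .
\end{equation}
We call a configuration \emph{tame} if
$$
\beta_z\le\tfrac12,\qquad|v|+\lambda\sv(Dv)\ge2\delta_0,\qquad e_Q\le\tfrac12\tau^2(1+b_Q)
$$
hold everywhere. A tame configuration is regular and has zero penalty.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Steps 1--3 show that almost minimizers are tame when $\ep$ is small. Steps 4--6 fix $\ep$ and produce the solution.

\step1{Energy bounds down to the scale of blocks}
Let $(u,A)$ be an almost minimizer. Fix any center, and let $100\rho\le r\le r_0=(\eta\tau^5)^{-1}$. Let $A'$ minimize $\int|\curl A'|^2$ among the potentials equal to $A$ outside $B_r$. Then $B'=\curl A'$ is harmonic in $B_r$, and $\int_{B_r}|B|^2=\int_{B_r}(|B'|^2+|B-B'|^2)$. Refill the blocks that meet $B_r$, using the potential $A'$.

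We compare $\mathcal G$ at the two configurations. In Lemma~\ref{lem:sign} we have $\eta(\tau^4r+\ep^{-7/2})\le2/\tau$, and in \eqref{refill} we use $\tau b_Q'\le b_Q'^2/\tau+\tau^3$. The result is
$$
\int_{B_r}\Big(e+\frac12|B-B'|^2+\sum P_Q^2\one_Q\Big)\le\frac C\tau F(u,A;B_{2r})+C\tau^3r^3 .
$$
Let $D(r)=F(u,A;B_r)/|B_r|$. Since $|B'|^2$ is subharmonic,
$$
D(r/2)\le(1+\tau^{-1/2})D(r)+C\tau^{-1/2}D(2r)+C\tau^4 .
$$
By \eqref{global}, $D(r_0)+D(2r_0)\le C\eta^4n\tau^{15}\le C\tau^{23}$. This is where the exponent $3/4$ is needed. After $O(\tau)$ iterations we obtain
\begin{equation}\label{Theta}
e_Q+b_Q\le\Theta=e^{C\sqrt\tau}\qquad\text{for every block }Q.
\end{equation}
Note that $\Theta=O(\ep^{-a})$ for every $a>0$.

By Lemma~\ref{lem:sign}, a modification in a ball of radius $2\rho$ that keeps $e_Q+b_Q\le\Theta^2$ changes $\eta\sigma$ by at most $\ep^2$. If a block had $e_Q>\frac12\tau^2(1+b_Q)$, then refilling it would lower $F$ by at least $\rho^3(\tau^2/4-C\ep^{1/2}\Theta)$, which is impossible. So the third condition of tameness holds. It follows that
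\begin{equation}\label{almost}
GL_\ep(u,A)\le GL_\ep(u',A')+3\ep^2
\end{equation}
for every modification in a ball of radius $\rho$ that raises each $e_Q$ by at most $1$ and changes each $b_Q$ by at most $1/4$, since the penalty remains zero.

\step2{The magnetic field at scale $\ep$}
We claim that, for every center,
\begin{equation}\label{morrey}
\int_{B_r}e\le Cr^2/\ep+C\Theta^4(r\rho)^{3/2},\qquad\ep\le r\le\rho .
\end{equation}
For $r\ge\rho\Theta^{-2}$ this follows from \eqref{Theta}. For smaller $r$, refill the cube of side $2r$ and use Lemma~\ref{lem:fill} and \eqref{almost}.

Next apply \eqref{almost} to $(u,A\pm\ep a)$, with $a\in H_0^1(B_\rho)$ of unit $H^1$ norm. This shows that
$$
\curl B=J+\diver Y\quad\text{in }B_\rho,\qquad\|J-\ip{iu}{\nabla_Au}\|_{L^2(B_\rho)}+\|Y\|_{L^2(B_\rho)}\le C\ep,
$$
for a vector field $J$ and a matrix field $Y$, which we extend by zero. In particular $|J|^2$ satisfies the bound \eqref{morrey}. Since $\diver B=0$,
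$$
B=\curl G*J+\curl G*\diver Y+H\quad\text{in }B_\rho,
$$
with $H$ harmonic. The second term is $O(\ep)$ in $L^2$. By \eqref{Theta} and the mean value property, $|H|\le C\rho\Theta$ in $B_{\rho/2}$. Fix $R\ge1$. The part of $J$ outside $B_{2R\ep}$ contributes, at each point of $B_{R\ep}$, at most
$$C\sum_{r\text{ dyadic}}r^{-1/2}\|J\|_{L^2(B_r)}\le C\rho\Theta^2.$$
The part inside contributes at most $CR\ep\|J\|_{L^2(B_{2R\ep})}=o(1)$ in $L^2(B_{R\ep})$. As $\rho\ep^{3/2}\le C$, we conclude that
\begin{equation}\label{field}
\|B\|_{L^2(B_{R\ep})}\le C_R\Theta^2 .
\end{equation}
Thus $\beta_z\le C\ep^{1/2}\Theta^2=o(1)$. Refilling once more, now using \eqref{field}, gives $\int_{B_{R\ep}}e\le C_R\ep$.

\step3{Almost minimizers are tame}
Take any sequence $\ep\to0$, with almost minimizers and points $x_\ep$. Use the gauge in which $\widetilde A$ is radial around $x_\ep$. By \eqref{field}, $\ep A(x_\ep+\ep\,\cdot)\to0$ in $L^2_\loc$. The maps $u(x_\ep+\ep\,\cdot)$ are bounded in $H^1_\loc$. By \eqref{almost}, they minimize $E_1$ on each fixed ball up to an error $o(1)$. A subsequence converges weakly to a map $U$. Interpolating linearly between these maps and a competitor for $U$, across a shell of small energy, shows that $U$ is an entire minimizer.

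The differences between the radial gauges converge smoothly to constants, so $v(x_\ep+\ep\,\cdot)\to U*\varrho_{R_0}$ in $C^1_\loc$. By \eqref{R0}, the limit of $|v|+\lambda\sv(Dv)$ at $x_\ep$ is at least $3\delta_0$. Hence all almost minimizers are tame for small $\ep$. We now fix such an $\ep$.

\step4{Selection of a cluster}
Let $(u_k,A_k)$ be a minimizing sequence for $\mathcal G$. On regular configurations, $\mathcal G$ is invariant under gauge transformations and translations in $\rho\Z^3$. We take $A_k$ divergence free and bounded in $\dot H^1$. By \eqref{active} and \eqref{global}, the set $\{|v_k|\le1/2\}$ is covered by a bounded number of balls of radius $C\lambda$. Along a subsequence it splits into a fixed number of clusters, of bounded diameter and diverging mutual distances.

After translation to the $i$th cluster, a subsequence converges weakly in $H^1_\loc$ to some $(u^i,A^i)$, and $v_k$ converges in $C^1_\loc$. The limit is regular, and its vortex link is isotopic to that of the cluster for large $k$. Additivity of the signature, lower semicontinuity, and \eqref{global} give
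$$
\sum_i\sigma(u^i,A^i)\ge\frac n2\ge\frac1\eta\sum_iGL_\ep(u^i,A^i).
$$
By \eqref{active}, each limit has energy at least $c\ep$. So one of them, which we call $(u,A)$, has signature at least $c\ep/\eta\ge\ep^{-p}$. We translate the sequence to this cluster.

This limit has zero penalty. Indeed, for $a\in C_c^\infty$ small in $H^1$, the configurations $(u_k,A_k+a)$ remain regular, with zero penalty and the same signature. The required smallness does not depend on $k$. Hence $\curl B_k-\ip{iu_k}{\nabla_{A_k}u_k}\to0$ in $H^{-1}_\loc$, and $B_k\to B$ strongly in $L^2_\loc$. So $b_Q$ converges, while $e_Q$ is lower semicontinuous. Thus $(u,A)$ is tame.

\step5{Transplanting competitors}
Let $(u',A')$ be regular, with $|u'|\le1$, zero penalty, and $\sigma(u',A')=\sigma(u,A)$. We claim that
\begin{equation}\label{claim}
GL_\ep(u',A')\ge GL_\ep(u,A),\quad\text{and $(u',A')$ is tame if }GL_\ep(u',A')\le GL_\ep(u,A)+\ep^2 .
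\end{equation}
Given $a>0$, choose an arbitrarily large spherical shell of thickness $20\rho$ on which $(u',A')$ and a subsequence of $(u_k,A_k)$ have energy less than $a$. We may assume that it encloses the cluster and the vortex link of $(u',A')$. If $a$ is small, then \eqref{active} shows that the averages $v$ do not vanish in its middle half. The shell is simply connected, so we can choose gauges in which they are positive there. Poincar\'e's inequality on balls of radius $C\lambda$ then bounds $\|u-1\|_{H^1}^2+\|A\|_{L^2}^2$ by $C_\ep a$ in this region, for both configurations.

Interpolate linearly, across a layer of unit thickness in the middle of the shell, between $(u',A')$ inside and $(u_k,A_k)$ outside. The glued configuration has energy at most $C_\ep a$ in the shell. So it is regular and has zero penalty. Its signature is $\sigma(u_k,A_k)$, by additivity. By lower semicontinuity in the enclosed ball, its value of $\mathcal G$ is at most
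$$
\inf\mathcal G+GL_\ep(u',A')-GL_\ep(u,A)+o(1),
$$
where $o(1)$ is small when $a$ is small and the shell and $k$ are large. This proves the first part of \eqref{claim}. In the second case the glued configuration is an almost minimizer, hence tame. Tameness is local and the shell is arbitrarily large, so $(u',A')$ is tame.

\step6{Conclusion}
Let $(u_t,A_t)$ be a path as in (c), and let $\hat u_t$ be the truncation of $u_t$. Convergence in $\mathcal C$ implies strong convergence of $B$ in $L^2$, since each term of the energy is lower semicontinuous. Thus $\beta_z$ and $b_Q$ are continuous in $t$. As long as all $\beta_z<1$, so is $v$, in $C^1_\loc$ in the radial gauge. The energy is uniformly small outside a large ball, so all the conditions of tameness hold there.

It follows that the set of $t$ for which $(\hat u_t,A_t)$ is tame, with vortex link isotopic to that of $(u,A)$, is closed. It contains $0$. Let $t$ belong to it. By \eqref{claim}, truncation lowers the energy of $(u_t,A_t)$ by at most $\ep^2$. Hence, for $s$ close to $t$, the configuration $(\hat u_s,A_s)$ has zero penalty. It is also regular, with an isotopic vortex link. By \eqref{claim} it is tame. So the set is open, and equals $[0,1]$. A last use of \eqref{claim} gives $GL_\ep(u_t,A_t)\ge GL_\ep(u,A)$. This proves (c).

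Item (a) was proved in Step 4. Item (b) follows by applying (c) to the path $(u+t\varphi,A+ta)$. In particular $(u,A)$ is a weak solution of \eqref{GLeq}. Since $|u|\le1$ and $\diver A=0$, it is smooth by elliptic regularity.
\end{proof}

\end{document}
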